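\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{longtable}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathcal V}
\newcommand{\eps}{\epsilon}
\numberwithin{equation}{section}

\title[Continuous families of Poincar\'e--Einstein fillings]{Continuous families of Poincar\'e--Einstein metrics\\ with the same conformal infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
In every dimension at least six, we construct a conformal class of positive Yamabe type which bounds a torus of Poincar\'e--Einstein metrics, each isometry class occurring only finitely many times in the torus. The dimension of the torus grows with that of the manifold. In every dimension at least eleven, we obtain a circle of static fillings with the same finiteness property for local isometry classes. This answers a question of Anderson on the fibres of the boundary map, in its strong form where isometric fillings are identified. The metrics bifurcate from thin anti-de Sitter black branes. Their conformal infinity is twisted so that the translations broken by the bifurcation still act on the solutions, but are not induced by isometries of the boundary.
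\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $X$ be the interior of a compact $(n+1)$-manifold with boundary. A Poincar\'e--Einstein metric on $X$ is a conformally compact metric with $\Ric(g)=-ng$. The boundary map $\Pi$ sends such a metric, taken modulo the diffeomorphisms which fix $\partial X$ pointwise, to its conformal infinity. How large can a fibre of $\Pi$ be? A metric for which $\Delta_L+2n$ has no $L^2$ kernel is isolated in its fibre \cite{GL,Bi,Lee}. Fibres with several points are classical: two Schwarzschild--anti-de Sitter metrics can share their conformal infinity \cite{HP}, and a flat torus bounds countably many toral black holes \cite[\S2]{An2}. Anderson \cite[\S2]{An1} asked whether there are continuous families as well:
\begin{quote}
``Is it possible that $\Pi$ maps a connected manifold or variety of dimension $\ge1$ onto a point $\gamma\in\mathcal C$?''
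\end{quote}
Here $\mathcal C$ is the space of conformal classes. On such a fibre, the semi-classical sum over fillings in the AdS/CFT correspondence has to be replaced by an integral \cite[\S2]{An2}.

Delay \cite{De} recently constructed Poincar\'e--Einstein metrics in dimension nine which are not invariant under some rotations of their conformal infinity. The orbit of one of them under these rotations lies in a fibre of $\Pi$, and so gives a formal answer to the question, but all its members are isometric. Such orbits were not what was at stake in \cite{An1}, where they are ruled out by the isometry extension statement \cite[Th.~2.4]{An1} that \cite{De} disproves. The remaining problem is whether the \emph{geometry} of a filling can vary continuously while its conformal infinity stays fixed. We show that it can.

Our building blocks are the anti-de Sitter black branes
\begin{equation}\label{brane}
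g_k=dt^2+a(t)^2d\tau^2+r(t)^2g_{S^p}+k^{-2}f(t)^2|dx|^2
\end{equation}
on $X_0=\R^2\times S^p\times T^q$, with $p,q\ge2$. Here $(t,\tau)$ are polar coordinates on $\R^2$, $T^q=\R^q/2\pi\Z^q$, and $k>0$ is a parameter. We shall twist $X_0$ in two ways. For the first one, let $q=2m$ and let $L\to T^{2m}$ be a complex line bundle whose Chern class is the standard unimodular symplectic class. Its circle bundle is a Heisenberg nilmanifold $\mathrm{Nil}^{2m+1}$.

\begin{theorem}\label{thm:main}
Let $p\ge2$, $m\ge1$ and $X=L\times S^p$. There are a locally homogeneous metric $\gamma$ of positive scalar curvature on $\partial X=\mathrm{Nil}^{2m+1}\times S^p$ and a smooth family $(g_s)_{s\in T^{2m}}$ of Poincar\'e--Einstein metrics on $X$, all with conformal infinity $[\gamma]$, such that each isometry class contains $g_s$ for only finitely many values of $s$.
\end{theorem}

Taking $p=2$ or $p=3$, we get in every dimension $d\ge6$ a family with at least $d-5$ effective parameters. The boundary is connected and $\pi_1(X,\partial X)=0$. The metrics of theorem \ref{thm:main} are locally isometric to one another, and they are told apart by a holonomy. The second twist makes the local geometry vary too.

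\begin{theorem}\label{thm:local}
Let $p\ge2$. There are a simply connected principal $T^2$-bundle $F$ over a K3 surface, a metric $\gamma$ of constant positive scalar curvature on $S^1\times S^p\times S^1\times F$, and a smooth family $(g_s)_{s\in S^1}$ of static Poincar\'e--Einstein metrics on $X=\R^2\times S^p\times S^1\times F$, all with conformal infinity $[\gamma]$, with the following property. For each $s$, there are only finitely many $s'$ such that some non-empty open set of $(X,g_s)$ is isometric to an open set of $(X,g_{s'})$.
\end{theorem}

This covers every dimension $d=p+9\ge11$. We know of no earlier example of a conformal class with uncountably many non-isometric Poincar\'e--Einstein fillings.

The mechanism is the following. A thin black brane is unstable under long waves in the directions $x$, and non-uniform branes bifurcate from it. Their translates have the same conformal infinity, but they are isometric. We twist the boundary so that translations remain symmetries of the \emph{equations} satisfied by the components of the metric, while they are no longer induced by isometries of the boundary. For theorem \ref{thm:main} they become the magnetic translations of a line bundle, which exist only on a covering space. For theorem \ref{thm:local} they are coupled to a rotation of the K\"ahler forms of a hyperk\"ahler metric, which is not realised by any flow.

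\medskip\noindent\emph{Strategy of the proof.} There are five steps.
\begin{enumerate}[label=\arabic*.]
\item \emph{The black branes} (section \ref{sec:branes}). We normalise \eqref{brane} by $r(0)=1$ and $\Ric=-n\eps^2g$. As $\eps\to0$, it converges to the product of the Schwarzschild metric with a flat torus, and its Weyl tensor is $O(r^{-2})$ uniformly in $\eps$.
\item \emph{The critical wave number} (sections \ref{sec:spectrum} and \ref{sec:kernel}). For suitable small $\eps$, an eigenvalue of the Einstein operator changes sign at some $k=k_*$. In a class of tensors with enough symmetries, the kernel at $k_*$ is a line.
\item \emph{The twist} (section \ref{sec:twist}). On the twisted manifolds, the Einstein equation reduces to an equation on $X_0$. It depends on a small parameter $b$, and it is translation invariant for every $b$.
\item \emph{Bifurcation} (section \ref{sec:bif}). The Lyapunov--Schmidt equation is odd for every $b$, so the change of sign gives a non-uniform solution for $b\ne0$ as well. Its translates are the metrics $g_s$.
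\item \emph{The isometry classes} (section \ref{sec:iso}). A convex function shows that isometries preserve the submanifold $\{t=0\}$. Its normal holonomy in the first case, and its intrinsic geometry in the second, determine $s$ up to finitely many choices.
\end{enumerate}

The branes \eqref{brane} with $q=1$ were found numerically in \cite{CH,MRS}; see \cite{Bo} for related existence theorems. The instability is that of Gregory and Laflamme \cite{GrL}, and it comes from the negative mode of the Schwarzschild metric \cite{GPY,Re}. Non-uniform strings were computed in \cite{Gu} and, with a negative cosmological constant, the instability and the non-uniform branch were studied numerically in \cite{BDR,Ds}. We prove here everything that we use about these objects. Two techniques are taken from \cite{De}. One is the comparison of the spectrum with that of a Ricci-flat limit, with simplicity read off at the singular orbit. The other is the odd Lyapunov--Schmidt reduction in Bianchi gauge, which needs a change of sign but no transversality. The bundle $F$ is of the type introduced in \cite{GP}, and rotating coframes like ours appear in the helical black holes of \cite{DH}.

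\section{Notation and conventions}\label{sec:notation}

\emph{Conventions.} We write $\delta$ for the negative of the divergence, $\delta^*$ for its adjoint, and $\beta(h)=\delta h+\frac12d\tr h$. The curvature acts on symmetric tensors by $\mathring R$, with $\mathring Rg=\Ric$. Throughout, $n=p+q+1\ge5$ and our metrics satisfy $\Ric=-n\eps^2g$. Multiplying them by $\eps^2$ restores the normalisation of the introduction. The Einstein operator is
$$P=\nabla^*\nabla-2\mathring R=\Delta_L+2n\eps^2 .$$
A dot denotes $d/dt$. Conformally compact means that $\rho^2g$ extends to a $C^2$ metric on $\overline X$, where $\rho$ is a defining function. Our conformal infinities are smooth, so the Einstein metrics are polyhomogeneous in a suitable collar \cite{CDLS}.

\emph{Weighted spaces.} Let $\eps>0$ and $\rho=e^{-\eps t}$. We write $C^j_\nu=\rho^\nu C^{j,1/2}$, where the H\"older norms are those of $g_k$. We shall see that $g_k$ has a $C^3$ compactification. By \cite[Th.~C, Prop.~D]{Lee}:
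\begin{itemize}
\item for $0<\nu<n$, the operator $P:C^2_\nu\to C^0_\nu$ is Fredholm of index zero, and its kernel is the $L^2$ kernel;
\item no such $\nu$ is an indicial root (the roots refer to pointwise norms);
\item the essential $L^2$ spectrum of $P$ is $[n^2\eps^2/4,\infty)$.
\end{itemize}
Hence the range of $P$ is the annihilator of its kernel for the $L^2$ pairing. The same holds on the tensors invariant under a compact group of isometries. It also follows that
\begin{equation}\label{improve}
h\in C^2_\nu,\quad Ph\in C^0_{\nu'},\quad 0<\nu<\nu'<n\quad\Longrightarrow\quad h\in C^2_{\nu'} .
\end{equation}

\emph{Main notation.}
\begin{longtable}{p{0.25\textwidth}p{0.67\textwidth}}
$Y$, $g_Y$ & $\R^2\times S^p$, with the metric $dt^2+a^2d\tau^2+r^2g_{S^p}$\\
$G$, $Z$ & the group $SO(2)\times O(p+1)$ acting on $Y$; the field $\partial_\tau$\\
$\alpha_a,\alpha_r,\alpha_f$ & $\dot a/a$, $\dot r/r$, $\dot f/f$\\
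$D_a,D_r$ & $\alpha_a-\alpha_f$, $\alpha_r-\alpha_f$\\
$\V$, $H$ & $ar^pf^q$, and $\dot\V/\V=\alpha_a+p\alpha_r+q\alpha_f$\\
$E$, $e_j$ & the bundle $TY\oplus\R^q$, identified with $TX_0$ through the orthonormal fields $e_j=kf^{-1}\partial_{x_j}$\\
$\ell(h)$ & for a $G$-invariant tensor $h$, its eigenvalue on $TS^p$ along $\{t=0\}$
\end{longtable}
Tensors on $X_0$ are regarded as sections of $S^2E^*$. With this identification, neither the spaces $C^j_\nu$ nor the $L^2$ pairing, taken with the measure $f^qdv_Y\,dx$, depend on $k$.

\section{The black branes}\label{sec:branes}

The tangential components of $\Ric(g_k)=-n\eps^2g_k$ are
\begin{equation}\label{ode}
\dot\alpha_a+H\alpha_a=\dot\alpha_f+H\alpha_f=n\eps^2,\qquad \dot\alpha_r+H\alpha_r=n\eps^2+\frac{p-1}{r^2}.
\end{equation}
Given \eqref{ode}, the remaining component is equivalent to the constraint
\begin{equation}\label{constraint}
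H^2-\alpha_a^2-p\alpha_r^2-q\alpha_f^2=\frac{p(p-1)}{r^2}+n(n-1)\eps^2 .
\end{equation}
We begin with the existence of the solution which closes up smoothly at $t=0$.

\begin{lemma}\label{lem:exist}
For $0\le\eps<1$, there is a unique solution of \eqref{ode} on $[0,\infty)$ such that $a/t$, $r$, $f$ are smooth, even, and equal to $1$ at $t=0$. It is analytic in $(t,\eps)$ and satisfies \eqref{constraint}. For $t>0$,
\begin{equation}\label{signs}
D_a=\V^{-1},\qquad D_r>0,\qquad 0\le\alpha_f\le\eps,\qquad n\eps\le H\le n\eps\coth\eps t .
\end{equation}
For $\eps=0$, $f=1$ and $g_Y$ is the Schwarzschild metric: $\dot r^2=1-r^{1-p}$ and $a=2\dot r/(p-1)$.
\end{lemma}
\begin{proof}
Allow arbitrary positive values $r_0=r(0)$ and $f_0=f(0)$, with $\dot a(0)=1$. Then \eqref{ode} is equivalent to
\begin{equation}\label{integral}
\begin{gathered}
r^pf^q\dot a=r_0^pf_0^q+n\eps^2\int_0^t\V,\qquad \V\alpha_f=n\eps^2\int_0^t\V,\\
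\V\alpha_r=\int_0^t\V\big(n\eps^2+(p-1)r^{-2}\big).
\end{gathered}
\end{equation}
Given a triple $(a/t,r,f)$, compute new functions $f$ and $r$ by integrating the last two equations, and then use them in the first one to compute a new $a/t$. This map has Lipschitz constant $O(t_0^2)$ for the sup norm on $|t|\le t_0$. Applied to even holomorphic functions on a small disc, it gives a local solution which is analytic in $(t,\eps,r_0,f_0)$. The same estimate gives uniqueness, for \eqref{integral} and for its linearisation.

The difference $\mathsf c$ of the two sides of \eqref{constraint} is bounded near $t=0$, and \eqref{ode} gives $\dot{\mathsf c}=-2H\mathsf c$. So $\V^2\mathsf c$ is constant, hence zero.

By \eqref{integral}, $D_a=\V^{-1}$, $D_r>0$ and $\alpha_f\ge0$. Since $\alpha_a^2+p\alpha_r^2+q\alpha_f^2\ge H^2/n$, the constraint gives $H\ge n\eps$. Therefore $\V\alpha_f\le\eps\int_0^t\dot\V=\eps\V$. Finally
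$$\dot H=n\eps^2-\alpha_a^2-p\alpha_r^2-q\alpha_f^2\le n\eps^2-H^2/n,$$
which gives the upper bound on $H$ (to be read as $n/t$ when $\eps=0$). The three logarithmic derivatives lie between $0$ and $H$, so the solution is global. The formulas for $\eps=0$ are checked by substitution.
\end{proof}

To pass to the limit $\eps\to0$ in the spectral problem, we need a curvature bound that does not depend on $\eps$.

\begin{lemma}\label{lem:weyl}
The Weyl tensor of $g_k$ satisfies $|W|\le Cr^{-2}$, with $C=C(p,q)$. For $\eps>0$, each of $\rho a$, $\rho r$, $\rho f$ has the form $c_0+c_2\rho^2+O(\rho^4)$ with $c_0>0$, and this expansion can be differentiated in $t$. In particular $\rho^2g_k$ is $C^3$ up to the boundary.
\end{lemma}
\begin{proof}
The constraint can be rewritten as
\begin{multline}\label{star}
n(n-1)(\eps^2-\alpha_f^2)+p(p-1)r^{-2}\\
=2(n-1)\alpha_f(D_a+pD_r)+2pD_aD_r+p(p-1)D_r^2 ,
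\end{multline}
and all the terms are non-negative. We claim that both sides are at most $Cr^{-2}$.

By \eqref{constraint}, $\alpha_r^2\le r^{-2}+C\eps^2$, that is $\dot r\le1+C\eps r$. For $\eps t\le1$ this gives $\eps r\le C$, which bounds the left-hand side of \eqref{star}.

Now let $\eps t\ge1$. We have $H\le C\eps$ on $[t-\frac1{2\eps},t]$, so \eqref{integral} gives $\alpha_f(t)\ge c\eps$. Put $D=D_a+pD_r\le C\eps$. Then $\dot D=-HD+p(p-1)r^{-2}$ and $H-2\alpha_r\ge c\eps$, so
$$\frac d{dt}(r^2D)\le p(p-1)-c\eps\,r^2D .$$
As $r^2D\le C/\eps$ at $t=1/\eps$, this bound persists. Hence the right-hand side of \eqref{star} is at most $C\eps D\le Cr^{-2}$, and the claim is proved.

The curvature operator is diagonal in the obvious frame. On the planes tangent to the level sets of $t$, its eigenvalues are $-\alpha_a\alpha_r$, $-\alpha_a\alpha_f$, $-\alpha_r\alpha_f$, $-\alpha_f^2$ and $r^{-2}-\alpha_r^2$. By the claim, each is $-\eps^2+O(r^{-2})$. The Einstein equation then gives the same estimate for the planes containing $\partial_t$.

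Fix $\eps>0$. The function $r$ grows exponentially, and $D_a$, $D_r$, $\eps-\alpha_f$ are $O(r^{-2})$. So $\rho a$, $\rho r$, $\rho f$ have positive limits, which they approach at the rate $\rho^2$. It follows that $D_a=O(\rho^n)$ and, since $n>4$,
$$D_r=(p-1)\V^{-1}\int_0^t\V r^{-2}=c\rho^2+O(\rho^4).$$
By \eqref{star}, $\alpha_f=\eps+c'\rho^2+O(\rho^4)$. Integrating gives the expansions, and \eqref{ode} gives those of the derivatives.
\end{proof}

The conformal infinity determines the ratio $\Lambda(\eps)=\lim_{t\to\infty}a/r$. The solution with initial values $(r_0,f_0)$ is a rescaling of the normalised solution with parameter $\eps r_0$, so for it the ratio is $\Lambda(\eps r_0)$.

\begin{lemma}\label{lem:ratio}
The function $\Lambda$ is $C^1$ on $(0,1)$, and $\partial_{r_0}\log(a/r)|_{r_0=1}\to\eps\Lambda'(\eps)/\Lambda(\eps)$ as $t\to\infty$. There are arbitrarily small $\eps$ with $\Lambda'(\eps)\ne0$.
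\end{lemma}
\begin{proof}
The vector $(\alpha_a,\alpha_r,\alpha_f,1/r)$ solves an autonomous system and tends to the rest point $(\eps,\eps,\eps,0)$. The eigenvalues of the linearisation there are $-n\eps$, $-n\eps$, $-2n\eps$, $-\eps$. So the derivative of this vector with respect to $r_0$ decays exponentially, locally uniformly in $r_0$. We may thus differentiate $\int_1^\infty(\alpha_a-\alpha_r)\,dt$ under the integral sign, which proves the first two assertions.

By \eqref{ode}, $\V(\alpha_r-\alpha_a)$ is increasing. Once $a/r$ is decreasing, it therefore remains so. For $\eps=0$, $a/r\to0$, so there are times $T$ at which $a/r$ is arbitrarily small and has a negative derivative. By continuity in $\eps$, we obtain $\Lambda(\eps)\to0$ as $\eps\to0$. Since $\Lambda>0$, it is not constant on any interval $(0,\eps_0)$.
\end{proof}

\section{The spectrum of the black branes}\label{sec:spectrum}

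All the tensors of this section are $G$-invariant. The connection of $g_k$ on $E$ is that of $g_Y$ in the directions of $Y$, and
$$\nabla_{e_j}=kf^{-1}\partial_{x_j}+\alpha_fJ_j,$$
where $J_j$ is the infinitesimal rotation of the plane $(\partial_t,e_j)$. On a Fourier mode $u\,e^{i\xi\cdot x}$, with $u$ a complex section over $Y$, $P$ therefore acts through a self-adjoint operator on $L^2(Y,f^qdv_Y)$. Up to a rotation of $\R^q$, this operator depends only on $\kappa=k|\xi|$. We call it $P_\kappa$. Its quadratic form is $Q_\kappa(u)=\int\mathsf q_\kappa(u)$, where
$$\mathsf q_\kappa(u)=|\nabla^Yu|^2+\big|i\kappa f^{-1}u+\alpha_fJ_1u\big|^2+\sum_{j\ge2}|\alpha_fJ_ju|^2-2\langle\mathring Ru,u\rangle .$$
The next estimate confines the non-positive directions to the region where the brane is close to its Ricci-flat limit.

\begin{lemma}\label{lem:lower}
There is $C_0=C_0(p,q)$ such that, for all $T\ge0$ and all $u$ in the form domain,
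$$\int_{t\ge T}\mathsf q_\kappa(u)\ \ge\ \int_{t\ge T}\Big(\frac{\kappa^2}{2f^2}-\frac{C_0}{r^2}\Big)|u|^2 .$$
\end{lemma}
\begin{proof}
We integrate by parts on $\{t\ge T\}$; the boundary term has the favourable sign. This gives
$$n\eps\int|u|^2\le\int H|u|^2\le2\int|u|\,|\nabla_{\partial_t}u|,\qquad\text{so}\qquad\int|\nabla^Yu|^2\ge\frac{n^2\eps^2}4\int|u|^2 .$$
Since $|J_1u|\le2|u|$ and $\alpha_f\le\eps$, the second term of $\mathsf q_\kappa$ is at least $(\frac12\kappa^2f^{-2}-4\eps^2)|u|^2$. The constant curvature part of $-2\langle\mathring Ru,u\rangle$ is $2\eps^2(|\tr u|^2-|u|^2)$, and the Weyl part is controlled by lemma \ref{lem:weyl}. As $n^2/4>6$, the terms in $\eps^2$ have a non-negative sum.
\end{proof}

For $\eps=0$ we have $P_\kappa=P_0+\kappa^2$, and $P_0$ is the Lichnerowicz Laplacian of the Schwarzschild metric on $S^2T^*Y$, and a rough Laplacian on the other blocks of $S^2E^*$. The curvature decays, so the essential spectrum of $P_0$ is contained in $[0,\infty)$.

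\begin{lemma}\label{lem:schw}
For $\eps=0$, the bottom of the spectrum of $P_0$ is a negative eigenvalue $-\kappa_c^2$. Every eigentensor $u$ with a negative eigenvalue satisfies $\ell(u)\ne0$.
\end{lemma}
\begin{proof}
\emph{Step 1: a test tensor.} The sectional curvatures of $g_Y$ are $r^{-p-1}$ times $\frac12p(p-1)$, $-\frac12(p-1)$ and $1$, for the plane $\R^2$, the mixed planes and the planes tangent to $S^p$ respectively. For $u=\varphi(r)\big(p(dt^2+a^2d\tau^2)-2r^2g_{S^p}\big)$, we find that $Q_0(u)$ is a positive multiple of
$$\int_1^\infty\Big[(1-r^{1-p})\Big(\Big(\frac{d\varphi}{dr}\Big)^2+\frac{p+2}{r^2}\varphi^2\Big)-\frac{(p-1)(p+2)}{r^{p+1}}\varphi^2\Big]r^p\,dr .$$
For $\varphi=r^{-p-1}$ this integral equals $-\frac{(p-1)(2p+3)}{(2p+2)(p+3)}<0$.

\smallskip
\emph{Step 2: the value at $t=0$.} Let $u$ be a real eigentensor with a negative eigenvalue. It is a section of $S^2T^*Y$. Its trace and its divergence are $L^2$ solutions of the same eigenvalue equation for non-negative Laplacians, so they vanish. By invariance, $u=u'+u''r^2g_{S^p}$, where $u'$ is a rotation invariant tensor on $\R^2$ and $u''$ is a radial function.

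Suppose that $\ell(u)=u''(0)=0$. At the origin $u'$ is a multiple of the metric, so $u(0)=0$ by the trace condition. Since $u$ is analytic, it has a first non-zero Taylor term $(u'_d,u''_d)$, of degree $d\ge1$ in the coordinate $z=te^{i\tau}$. At leading order, the eigenvalue equation says that its components are harmonic on $\R^2$. The radial polynomials $u''_d$ and $\tr u'_d$ therefore vanish. By rotation invariance,
$$u'_d=\operatorname{Re}\big(c\,|z|^{d-2}\bar z^2dz^2\big).$$
At leading order, $\delta u=0$ says that this quadratic differential is holomorphic. So $c=0$, a contradiction. The operator is real and $\ell$ is injective on each real eigenspace, so the conclusion holds for complex eigentensors too.
\end{proof}

Let $\mu(\kappa)$ be the bottom of the spectrum of $P_\kappa$. We now locate the critical wave number.

\begin{proposition}\label{prop:threshold}
For every small $\eps>0$ there is $k_*>0$ with the following properties.
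\begin{enumerate}[label=\textup{(\roman*)}]
\item The kernel of $P_{k_*}$ is a complex line, on which $\ell$ is injective.
\item $P_\kappa$ has no kernel for $\kappa\ge\sqrt2\,k_*$.
\item For $\kappa$ near $k_*$, $\mu(\kappa)$ is a simple isolated eigenvalue, and it has the sign of $\kappa-k_*$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $\kappa_-=\frac9{10}\kappa_c$ and $\kappa_+=\frac{11}{10}\kappa_c$, so that $\kappa_+<\sqrt2\,\kappa_-$.

\smallskip
\emph{Step 1: compactness.} Let $\eps_j\to0$ and $\kappa_j\ge\kappa_-$, and let $u_j\ne0$ satisfy $Q_{\kappa_j}(u_j)\le0$ for the metric with parameter $\eps_j$. Normalise by $\int r^{-2}|u_j|^2=1$. Lemma \ref{lem:lower} with $T=0$ gives
$$\kappa_j^2\int f^{-2}|u_j|^2\le2C_0 .$$
The function $r/f$ increases from the value $1$. Hence $\kappa_j^2\le2C_0$ and
$$\int_{t\ge T}r^{-2}|u_j|^2\le\frac{2C_0}{\kappa_-^2}\,\frac{f(T)^2}{r(T)^2}=:\eta_j(T),\qquad \lim_{T\to\infty}\lim_{j\to\infty}\eta_j(T)=0 .$$
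Using lemma \ref{lem:lower} again, we get $\int_{t\le T}\mathsf q_{\kappa_j}(u_j)\le C_0\eta_j(T)$.

So, along a subsequence, $\kappa_j\to\kappa$, and $u_j$ converges to some $u$ weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$. The tail estimate gives $\int r^{-2}|u|^2=1$. Fatou's lemma gives $u\in L^2$. Lower semicontinuity gives $u\in H^1$ and $Q_\kappa(u)\le0$ for $\eps=0$. In particular $\kappa\le\kappa_c$.

If moreover $P_{\kappa_j}u_j=0$, the convergence is smooth on compact sets and $P_0u=-\kappa^2u$. Then $\ell(u_j)\to\ell(u)\ne0$, by lemma \ref{lem:schw}.

\smallskip
\emph{Step 2: consequences.} By step 1 and an argument by contradiction, the following holds for small $\eps$. The form $Q_\kappa$ is positive definite for $\kappa\ge\kappa_+$, and $\ell$ is injective on $\ker P_\kappa$ for $\kappa\ge\kappa_-$. Also $\mu(\kappa_-)<0$, because a compactly supported tensor which is negative for $\eps=0$ stays negative.

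\smallskip
\emph{Step 3: the change of sign.} Fix such an $\eps$. The operator $P_\kappa-P_0$ is a polynomial in $\kappa$ with bounded coefficients, so $\mu$ is continuous. Let $k_*=\sup\{\kappa:\mu(\kappa)<0\}$. Then $\kappa_-<k_*\le\kappa_+$ and $\mu(k_*)=0$. Zero lies below the essential spectrum, so it is an isolated eigenvalue, and it is simple by step 2. This gives (i) and (ii). Near $k_*$ the function $\mu$ is analytic \cite[Ch.~VII]{Ka} and not identically zero, so $k_*$ is an isolated zero. The definition of $k_*$ now gives (iii).
\end{proof}

\emph{From now on $\eps>0$ is fixed, so small that proposition \ref{prop:threshold} applies, and such that $\Lambda'(\eps)\ne0$.} The second condition excludes zero modes which do not depend on $x$.

\begin{lemma}\label{lem:neutral}
Let $u\in\ker_{L^2}P$ have the form
\begin{equation}\label{split}
u=u_0\,dt^2+u_1a^2d\tau^2+u_2r^2g_{S^p}+k^{-2}f^2\sum U_{ij}\,dx_idx_j,
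\end{equation}
with coefficients depending only on $t$. Then $u=0$.
\end{lemma}
\begin{proof}
The trace and the divergence of $u$ are in the $L^2$ kernels of $\nabla^*\nabla+2n\eps^2$ and $\nabla^*\nabla+n\eps^2$, so they vanish. Thus $u$ solves the linearised Einstein equation. Its coefficients decay exponentially. The trace-free part $U^\circ$ of $U$ satisfies $\frac d{dt}(\V\dot U^\circ)=0$. It is constant by regularity at $t=0$, hence zero, and we write $U=u_3I$.

Let $\psi=\frac12\int_0^tu_0$. The tensor $u-\mathcal L_{\psi\partial_t}g_k$ has no $dt^2$ component. It is the variation of $g_k$ for which $\log a$, $\log r$, $\log f$ vary by
$$y_1=\tfrac12u_1-\psi\alpha_a,\qquad y_2=\tfrac12u_2-\psi\alpha_r,\qquad y_3=\tfrac12u_3-\psi\alpha_f .$$
These functions are smooth and even, and $y_1(0)=0$ because $u_0(0)=u_1(0)$. So they solve the linearisation of \eqref{integral}. By uniqueness, they are the derivative of the family of solutions with parameters $(r_0,f_0)$, in the direction $(y_2(0),y_3(0))$.

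The three functions have the same limit $-\eps\psi(\infty)$. From $y_1-y_2\to0$ and lemma \ref{lem:ratio} we get $y_2(0)\Lambda'(\eps)=0$, so $y_2(0)=0$. Changing $f_0$ only multiplies $f$ by a constant. Hence $y_1=y_2=0$ and $y_3$ is constant, and then $y_3=0$. Thus $u=\mathcal L_{\psi\partial_t}g_k$. The trace condition says that $\V\psi$ is constant, so $\psi=0$.
\end{proof}

\section{The kernel at the critical wave number}\label{sec:kernel}

For each theorem we choose compact groups $\Gamma_0\subset\Gamma$ of isometries of $g_k$, and a function $\chi$ on $T^q$.

\smallskip
\emph{Case I} (theorem \ref{thm:main}). Here $q=2m$, $\R^q=\mathbb C^m$ and $\Gamma_0=G$. The group $\Gamma$ is generated by $G$, the permutations of the complex coordinates, the multiplication of one of them by $i$, and $(\tau,x)\mapsto(-\tau,\bar x)$. We put $\chi=\sum_{j=1}^q\cos x_j$.

\smallskip
\emph{Case II} (theorem \ref{thm:local}). Here $q=7$. The group $\Gamma_0$ is generated by $G$, the map $\tau\mapsto-\tau$, the translations in $x_2,\dots,x_7$, the map $(x_2,x_3)\mapsto-(x_2,x_3)$, and the signed permutations of $x_4,\dots,x_7$. The group $\Gamma$ is generated by $\Gamma_0$ and the map $(x_1,x_3)\mapsto-(x_1,x_3)$. We put $\chi=\cos x_1$.

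\smallskip
In both cases, translations in $x$ preserve the space of $\Gamma_0$-invariant tensors. The translation $\sigma$ by $(\pi,\dots,\pi)$ commutes with $\Gamma$. Let $\mathcal X\subset C^2_2$ and $\mathcal Y\subset C^0_2$ be the subspaces of $\Gamma$-invariant real tensors.

\begin{proposition}\label{prop:kernel}
For $k=k_*$, the kernel of $P:\mathcal X\to\mathcal Y$ is spanned by a tensor $\phi$ with $\ell(\phi)=\chi$. It involves only the Fourier modes $|\xi|=1$, and $\sigma\phi=-\phi$. The range of $P$ is the annihilator of $\phi$.
\end{proposition}
\begin{proof}
Expand an element of the kernel in Fourier modes. In both cases, a $\Gamma$-invariant tensor which does not depend on $x$ has the form \eqref{split}, so the mode $\xi=0$ vanishes by lemma \ref{lem:neutral}. The modes $|\xi|\ge\sqrt2$ vanish by proposition \ref{prop:threshold}(ii). By part (i) of that proposition, $\ell$ maps the $G$-invariant kernel elements with $|\xi|=1$ isomorphically onto the span of the functions $e^{\pm ix_j}$. This map commutes with $\Gamma$ and with complex conjugation. The real $\Gamma$-invariant functions in the span are the multiples of $\chi$. The description of the range was recalled in section \ref{sec:notation}.
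\end{proof}

\section{The twisted equations}\label{sec:twist}

For $b\ne0$ we now define a twisted metric $g_{b,k}$, and a way of transplanting to it the $\Gamma_0$-invariant tensors of $X_0$. The letter $N$ denotes a large integer.

\smallskip
\emph{Case I.} Let $\omega=\sum_jdx_{2j-1}\wedge dx_{2j}$ and $A=\frac b2\,\omega(x,dx)$, so that $dA=b\omega$. On $Y\times\R^q$ put
$$g_{b,k}=dt^2+a^2(d\tau+A)^2+r^2g_{S^p}+k^{-2}f^2|dx|^2 .$$
The fields $e_j=kf^{-1}(\partial_{x_j}-A_jZ)$ are orthonormal and orthogonal to $TY$. They identify the tangent bundle with $E$, and this defines the transplantation. The group $\Gamma$ acts isometrically. So do the magnetic translations
$$M_s(\tau,x)=\big(\tau-\tfrac b2\omega(s,x),\,x+s\big),\qquad s\in\R^q,$$
which act on $Z$-invariant sections of $S^2E^*$ as ordinary translations. The commutator of $M_s$ and $M_{s'}$ is the rotation of $\R^2$ by the angle $\pm b\,\omega(s,s')$.

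Let $b=b_N:=1/(2\pi N^2)$. Then the $M_\lambda$, for $\lambda$ in the standard basis of $2\pi N\Z^q$, commute. The quotient by the group which they generate is $X=L\times S^p$, where $L$ is a line bundle as in theorem \ref{thm:main} over $T_N=\R^q/2\pi N\Z^q$. The metric $g_{b,k}$ and all transplanted tensors descend to $X$.

\smallskip
\emph{Case II.} Let $K$ be the Kummer surface of $\mathbb C^2/\Z[i]^2$. The periods of $dz_1\wedge dz_2$ on $K$ lie in $\mathbb Q(i)$. By Yau's theorem \cite{Ya} and a scaling, $K$ has a hyperk\"ahler metric $g_K$ two of whose K\"ahler forms $\omega_1,\omega_2$, for anticommuting complex structures, have periods in $2\pi\Z$. Let $F\to K$ be a principal $T^2$-bundle with connection forms $\vartheta_1,\vartheta_2$ such that $d\vartheta_j=\omega_j$. The two classes are linearly independent, so $\pi_1(F)$ is finite. We replace $F$ by its universal cover, which is again a $T^2$-bundle over $K$. Write $x=x_1$ and put
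$$\eta_1+i\eta_2=e^{ibx}(\vartheta_1+i\vartheta_2),\qquad \Omega_1+i\Omega_2=e^{ibx}(\omega_1+i\omega_2),$$
$$\mathsf e_1=b\eta_1,\qquad \mathsf e_2=2b\eta_2,\qquad g_{b,k}=g_Y+f^2\big(k^{-2}dx^2+\mathsf e_1^2+\mathsf e_2^2+g_K\big).$$
A $\Gamma_0$-invariant tensor on $X_0$ consists of a tensor $h'$ on $Y\times\R/2\pi\Z$, a symmetric $2\times2$ block $U$ in the directions $e_2,e_3$, and a multiple $U_0$ of the identity in the directions $e_4,\dots,e_7$. We transplant it to
$$h'+f^2\Big(\sum U_{ij}\,\mathsf e_i\mathsf e_j+U_0\,g_K\Big).$$
For $b=b_N:=1/N$, everything descends to $X=Y\times(\R/2\pi N\Z)\times F$.

\smallskip
In both cases $\rho^2g_{b,k}$ is $C^3$ up to the boundary. Its boundary value $\gamma_{b,k}$ has constant scalar curvature, equal to that of the factor $S^p$ up to $O(b^2)$, hence positive for small $b$. In case I it is locally homogeneous.

We write $h$ both for a tensor on $X_0$ and for its transplant, and we consider the Einstein operator in Bianchi gauge:
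$$\mathcal E(b,k,h)=\Ric(g)+n\eps^2g+\delta_g^*\beta_{g_{b,k}}(h),\qquad g=g_{b,k}+h .$$
For $b=0$ we use the same formula on $X_0$, with $g_{0,k}=g_k$. The point of both twists is the following lemma.

\begin{lemma}\label{lem:reduce}
For $\Gamma_0$-invariant $h$, the tensor $\mathcal E(b,k,h)$ is the transplant of a $\Gamma_0$-invariant tensor on $X_0$. The resulting operator on $X_0$ has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item It commutes with $\Gamma$ and with the translations in $x$.
\item It is a smooth map from a neighbourhood of $(0,k_*,0)$ in $\R^2\times\mathcal X$ to $\mathcal Y$, with $\mathcal E(0,k,0)=0$ and $D_h\mathcal E(0,k,0)=\frac12P$.
\item For $h\in\mathcal X$ small, $\mathcal E(b,k,h)-\mathcal E(b,k,0)-\frac12Ph\in C^0_3$. Near infinity, $\mathcal E(b,k,0)-\rho^2S\in C^0_3$, where $S$ is a diagonal tensor with constant orthonormal components.
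\end{enumerate}
\end{lemma}
\begin{proof}
Case II is treated in appendix \ref{app:K3}. In case I, (i) holds because $\Gamma$ and the $M_s$ are isometries of $g_{b,k}$. Complete the $e_j$ to a frame by $Z$-invariant fields of $Y$. The only brackets which involve $b$ are
$$[e_i,e_j]=-bk^2f^{-2}\omega_{ij}Z .$$
By Koszul's formula, the connections of $g_{b,k}$ and $g_k$ differ, on $Z$-invariant tensors, by $bk^2$ times a fixed smooth tensor. This tensor is linear in $f^{-2}\omega\otimes Z^\flat$, so it is $O(\rho)$ with all its derivatives. Moreover, O'Neill's formulas \cite[Ch.~9]{Be} give
$$\mathcal E(b,k,0)=\frac{b^2k^4}{2f^4}\Big(m\,Z^\flat\otimes Z^\flat-a^2\sum_je_j^\flat\otimes e_j^\flat\Big).$$
Now $\mathcal E$ is a universal smooth expression in $h$, its first two covariant derivatives and the curvature of $g_{b,k}$. Its linearisation at an Einstein metric is $\frac12P$ \cite{Bi}, and the quadratic terms lie in $C^0_4$. Together with lemma \ref{lem:weyl}, this proves (ii) and (iii).
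\end{proof}

Small zeros of $\mathcal E$ are fillings of the prescribed boundary, and so are their translates.

\begin{lemma}\label{lem:einstein}
Let $b=b_N$ be small, let $k$ be close to $k_*$, and let $h\in\mathcal X$ be a small solution of $\mathcal E(b,k,h)=0$. For every $s\in T^q$, the metric
$$g_s=g_{b,k}+h(\cdot,x+s)$$
on $X$ is smooth, Einstein and conformally compact, with conformal infinity $[\gamma_{b,k}]$. It depends smoothly on $s$ in the interior, and $\rho^2g_s$ depends continuously on $s$ in $C^2(\overline X)$.
\end{lemma}
\begin{proof}
By lemma \ref{lem:reduce}(i), the translate of $h$ solves the same equation. The equation is elliptic, so $h$ is smooth in the interior. Apply the Bianchi operator of $g_s$. The gauge $1$-form $\varpi=\beta_{g_{b,k}}(g_s-g_{b,k})$ satisfies $\nabla^*\nabla\varpi-\Ric(\varpi)=0$. It tends to zero at infinity, and $\Ric(g_s)<0$ since $b$ and $h$ are small. So $\varpi=0$ by the maximum principle, and $g_s$ is Einstein.

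By lemma \ref{lem:reduce}(iii), $Ph+2\rho^2S\in C^0_3$ near infinity. Since $2$ is not an indicial root, there is a tensor $S'$ with constant orthonormal components such that $P(h-\rho^2S')\in C^0_3$, where $S'$ is cut off away from infinity. By \eqref{improve}, $h-\rho^2S'\in C^2_3$. The orthonormal frame fields are $\rho$ times $C^3$ fields on $\overline X$. Hence the components of $\rho^2h$ in boundary coordinates are $C^2$ up to $\rho=0$, and they vanish there. The same holds for the translates, with continuous dependence on $s$.
\end{proof}

\section{Bifurcation}\label{sec:bif}

\begin{proposition}\label{prop:bif}
Put $v_N=\sqrt{b_N}$. For $N$ large, there are $k_N$ and $h_N\in\mathcal X$ such that
$$\mathcal E(b_N,k_N,h_N)=0,\qquad k_N\to k_*,\qquad h_N/v_N\to\phi\ \text{ in }\mathcal X .$$
\end{proposition}
\begin{proof}
\emph{Step 1: the reduced equation.} The tensor $\phi$ lies in $C^2_\nu$ for all $\nu<n$, so pairing with it is continuous on $\mathcal X$ and $\mathcal Y$. Let $\mathcal X'\subset\mathcal X$ be its annihilator. By proposition \ref{prop:kernel}, at $k=k_*$ the map $(\psi,\Xi)\mapsto\frac12P\psi-\Xi\phi$ is an isomorphism from $\mathcal X'\times\R$ onto $\mathcal Y$. So, for $(b,k,v)$ near $(0,k_*,0)$, the equation
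\begin{equation}\label{LS}
\mathcal E(b,k,v\phi+\psi)=\Xi\,\phi
\end{equation}
has a unique small solution $(\psi,\Xi)\in\mathcal X'\times\R$, which is smooth in $(b,k,v)$. We have $\psi(0,k,0)=0$ and $\partial_v\psi(0,k_*,0)=0$, hence
\begin{equation}\label{psi}
\|\psi\|\le C\big(|b|+v^2+|v|\,|k-k_*|\big).
\end{equation}
Apply $\sigma$ to \eqref{LS}. By uniqueness, $\Xi$ is odd in $v$ for \emph{every} $b$. Thus $\Xi=v\,\Theta(b,k,v)$ with $\Theta$ continuous.

\smallskip
\emph{Step 2: the sign of $\Theta$.} Let $\theta(k)=\Theta(0,k,0)$. Differentiating \eqref{LS} in $v$ at $b=v=0$ gives
$$P(\phi+\partial_v\psi)=2\theta(k)\phi,$$
where $P$ is the operator of $g_k$. By \eqref{improve}, $\phi+\partial_v\psi\in L^2$. For $k\ne k_*$ close to $k_*$, $P$ is invertible on the $G$-invariant modes $|\xi|=1$, and $\phi$ belongs to these modes. Projecting onto them and pairing with $\phi$, we get
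$$\|\phi\|^2=2\theta(k)\,\langle P^{-1}\phi,\phi\rangle .$$
The spectral projection of $P_k$ for $\mu(k)$ is continuous in $k$, and the rest of the spectrum stays away from zero. Therefore
$$\langle P^{-1}\phi,\phi\rangle=\frac{\|\phi\|^2+o(1)}{\mu(k)}+O(1)\qquad(k\to k_*).$$
So $\theta(k)$ has the sign of $\mu(k)$, which is that of $k-k_*$.

\smallskip
\emph{Step 3: the solutions.} For each small $\iota>0$ and all large $N$, we now have
$$\Theta(b_N,k_*-\iota,v_N)<0<\Theta(b_N,k_*+\iota,v_N).$$
Let $k_N$ be a zero of $\Theta(b_N,\cdot,v_N)$ nearest to $k_*$. Then $k_N\to k_*$, and $h_N=v_N\phi+\psi(b_N,k_N,v_N)$ solves the equation. Since $b_N=v_N^2$, \eqref{psi} gives $\psi=o(v_N)$.
\end{proof}

\section{The isometry classes}\label{sec:iso}

Let $N$ be large, and let $g_s$ be the metrics which lemma \ref{lem:einstein} associates with $(b,k,h)=(b_N,k_N,h_N)$. In case II only $s=s_1\in\R/2\pi\Z$ matters. Put $w=\ell(h)$, so that
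\begin{equation}\label{w}
w/v_N\to\chi\quad\text{in }C^2(T^q).
\end{equation}
The zero set $B=\{t=0\}$ of the Killing field $Z$ is totally geodesic. Its metric is a warped product, with fibre $\big(S^p,(1+w(x+s))g_{S^p}\big)$ and base $B'$. Here $B'=T_N$ in case I, and $B'=(\R/2\pi N\Z)\times F$ in case II. We first show that these data are determined by the metric.

\begin{lemma}\label{lem:bolt}
For $N$ large, every isometry from $g_s$ to $g_{s'}$ maps $B$ to $B$. It induces an isometry of the bases $B'$ which takes $w(x+s)$ to $w(x+s')$. The same holds for isometries between the universal covers.
\end{lemma}
\begin{proof}
\emph{Step 1: the function $t^2$ is convex.} Write a tangent vector as $\zeta'+\zeta''$, with $\zeta'$ tangent to $\R^2$ and $\zeta''$ orthogonal to $\R^2$ for $g_{b,k}$. The Hessian of $t^2$ for $g_{b,k}$ has the eigenvalues $2$, $2t\alpha_a$, $2t\alpha_r$, $2t\alpha_f$. By \eqref{integral} and lemma \ref{lem:weyl}, it is bounded below by
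$$c\big(|\zeta'|^2+\min(t^2,1)\,|\zeta''|^2\big),$$
with $c>0$ independent of $N$.

Let $\mathsf D$ be the difference between the connections of $g_s$ and $g_{b,k}$. It is $Z$-invariant, and $|\mathsf D|+|\nabla\mathsf D|=o(1)\rho^2$ as $N\to\infty$. The Hessian changes by $-d(t^2)\circ\mathsf D$, which is $o(1)$ uniformly for $t\ge1$. Along $B$, the $\R^2$-component of $\mathsf D(\zeta'',\zeta'')$ is invariant under rotations, so it vanishes. For $t\le1$, the change is therefore at most
$$o(1)\big(t|\zeta'|^2+t|\zeta'||\zeta''|+t^2|\zeta''|^2\big).$$
Thus, for $N$ large, $t^2$ is convex for $g_s$, and strictly convex outside $B$.

\smallskip
\emph{Step 2: $B$ is preserved.} A bounded convex function on $\R$ is constant. So $B$ is the union of the complete geodesics along which $t$ is bounded. The Weyl tensor of $g_s$ is not identically zero, and it tends to zero as $t\to\infty$. Hence $t$ is bounded on a set if and only if that set lies at bounded distance from the points where $|W|$ is maximal. This holds in $X$ and, by cocompactness of the sets $\{t\le T\}$, in its universal cover. The description of $B$ is therefore invariant under isometries.

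\smallskip
\emph{Step 3: the base.} The Ricci endomorphism of $B$ is a scalar close to $p-1$ on $TS^p$, and it is close to $0$ on $TB'$. So an isometry maps spheres to spheres and descends to $B'$. It preserves the volume of the spheres, hence the warping function.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
We are in case I. By lemma \ref{lem:einstein}, the metrics $\eps^2g_s$ are Poincar\'e--Einstein, with the conformal infinity $[\gamma_{b,k}]$. It remains to prove the finiteness.

\smallskip
\emph{Step 1: a finite group.} Let $g_T$ be the metric of $B'=T_N$ for $s=0$, and let $\mathcal I$ be the compact group of its isometries which preserve $w$. Let $V$ be a Killing field in the Lie algebra of $\mathcal I$. By \eqref{w}, $w$ has a non-degenerate maximum, and $V$ vanishes there.

The metric $g_T$ is the lift of a metric on $T^q$ which tends to a flat one in $C^2$. For $N$ large, the harmonic representatives $\theta_j$ of the classes $[dx_j]$ therefore form a coframe. Killing fields preserve harmonic forms, so $d(\theta_j(V))=\mathcal L_V\theta_j=0$. The constants $\theta_j(V)$ vanish at the maximum, so $V=0$. Hence $\mathcal I$ is finite.

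\smallskip
\emph{Step 2: the normal holonomy.} By $O(p+1)$-invariance, the normal connection of $B$ for $g_s$ is pulled back from a connection over $T_N$. For $s\in[0,2\pi)^q$ and a loop $c$ in $T_N$, let $\mathcal H_s(c)\in U(1)$ be its holonomy along the translated loop $c-s$. On $Y\times\R^q$ we have $g_s=M_s^*g_0$, where $g_0$ denotes the member $s=0$ of the family. Conjugation by $M_s$ composes the deck transformation $M_\lambda$ with the rotation of angle $\pm b\,\omega(s,\lambda)$. With a fixed choice of sign, we obtain
$$\mathcal H_s(c)=e^{\pm ib\,\omega(s,[c])}\,\mathcal H_0(c),\qquad [c]\in2\pi N\Z^q .$$
As $[c]$ runs through the standard basis, the numbers $b\,\omega(s,[c])$ are the $\pm s_j/N$. So $\mathcal H_s$ determines $s\in[0,2\pi)^q$.

\smallskip
\emph{Step 3: conclusion.} Suppose that $g_s$ and $g_{s'}$ are isometric. By lemma \ref{lem:bolt}, the isometry preserves $B$. After composition with the translations by $-s$ and $s'$, it induces an element $\varphi$ of $\mathcal I$. It preserves the normal connection, and it either preserves or reverses the orientation of the normal bundle. So
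$$\mathcal H_{s'}(\varphi\circ c)=\mathcal H_s(c)^{\pm1}\qquad\text{for all loops }c .$$
Given $s$, this leaves at most $2|\mathcal I|$ possibilities for $\mathcal H_{s'}$, hence for $s'$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:local}]
We are in case II. The metrics $\eps^2g_s$ are Poincar\'e--Einstein with a common conformal infinity, by lemma \ref{lem:einstein}. They are static, because $\Gamma_0$ contains $O(2)$ acting on $\R^2$.

Suppose that $g_s$ and $g_{s'}$ have isometric open sets. Einstein metrics are real-analytic \cite{DK}, and ours are complete, so their universal covers are isometric \cite[Ch.~VI, \S6]{KN}. Lemma \ref{lem:bolt} then gives an isometry of $\R\times F$ which takes $w(x+s)$ to $w(x+s')$. The function $w$ is even and $2\pi$-periodic, so by \eqref{w} it is maximal exactly on $2\pi\Z$. Hence the slice $\{x\}\times F$ of $g_s$, with $x=-s$, is isometric to a slice $\{x'\}\times F$ of $g_{s'}$, with $x'\in-s'+2\pi\Z$.

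The reflection in $\Gamma$ makes the block $U$ diagonal at $x_1=0$. So the metrics of the two slices are
$$c_1\mathsf e_1^2+c_2\mathsf e_2^2+c_0\,g_K,$$
with the forms $\mathsf e_j$ evaluated at $x$ and at $x'$ respectively, and with the \emph{same} constants $c_0,c_1,c_2$, which are close to $1$. By \eqref{fibre} below, the Ricci endomorphism of such a metric has the two distinct positive eigenvalues $b^2c_1/c_0^2$ and $4b^2c_2/c_0^2$ on the torus fibres, and it is negative on the horizontal space. The isometry therefore preserves the torus fibration and covers an isometry $\varphi$ of $K$. It pulls $\eta_1(x')$ back to $\pm\eta_1(x)$. Taking exterior derivatives on $F$, we get
$$\varphi^*\Omega_1(x')=\pm\Omega_1(x),\qquad\text{where}\quad\Omega_1(x)=\cos(bx)\,\omega_1-\sin(bx)\,\omega_2 .$$
The isometry group of $K$ is finite, by Bochner's theorem, and $\Omega_1(x')$ determines $x'$ modulo $2\pi N$. Given $s$, there are thus finitely many possibilities for $s'$ modulo $2\pi$.
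\end{proof}

\section{Remarks on the fibres of the boundary map}\label{sec:remarks}

The first remark isolates the role of the twist.

\begin{remark}[What is deformed]
For $b=0$, the argument of section \ref{sec:bif} produces non-uniform black branes on $X_0$, whose translates form a single isometry class. For $b\ne0$ in case I, translating the solution by $s$ is equivalent to keeping it fixed and adding the flat connection $\pm b\,\omega(s,dx)$ to $L$. At infinity, the geometry is locally homogeneous and this change can be undone by a translation. In the interior, the translation would also move the maxima of $w$, so the change is visible. In case II, the position of these maxima singles out a K\"ahler form $\Omega_1(-s)$ of $K$, which turns with $s$.
\end{remark}

The second one concerns the Lorentzian setting.

\begin{remark}[Static black holes]
Away from $B$, the metrics of theorem \ref{thm:local} read $V_s^2d\tau^2+\hat g_s$, and $-V_s^2d\tau^2+\hat g_s$ is the exterior of a static vacuum black hole with a negative cosmological constant. These black holes share their conformal boundary and their surface gravity. They also have the same horizon volume, which is the integral over whole periods of a translated density. Yet their static data $(\hat g_s,V_s)$ fall into uncountably many isometry classes.
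\end{remark}

The last one records what is not proved here.

\begin{remark}[Dimensions four and five, and simply connected fillings]
In dimension three, Einstein metrics are hyperbolic and the fibres of $\Pi$ are discrete; see \cite[Rem.~2.2]{An1}. Our construction needs four dimensions for the Schwarzschild factor and two for the twist, so it says nothing about dimensions four and five. It also uses an infinite fundamental group, which is $\Z$ in theorem \ref{thm:local}. We do not know whether a simply connected manifold can carry a continuum of non-isometric Poincar\'e--Einstein metrics with the same conformal infinity.
\end{remark}

\appendix
\section{The reduced equation over a K3 surface}\label{app:K3}

We prove lemma \ref{lem:reduce} in case II. Let $Y'=Y\times\R$. The metric $g=g_{b,k}+h$ has the form $g'+\mathsf g$. Here $g'$ is a metric on $Y'$, and $\mathsf g$ is a family of metrics on $F$ parametrised by $Y'$:
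$$\mathsf g=\sum\mathsf G_{ij}\,\mathsf e_i\mathsf e_j+\lambda\,g_K,\qquad \mathsf G=f^2(I+U),\quad\lambda=f^2(1+U_0).$$

\subsection*{A.1. The fibre}
On each copy of $F$, we have $d\mathsf e_1=b\,\Omega_1$ and $d\mathsf e_2=2b\,\Omega_2$. The forms $\Omega_1,\Omega_2$ are parallel, their complex structures anticommute, and $\Ric(g_K)=0$. With $\mathsf J=\operatorname{diag}(1,4)$, O'Neill's formulas give
\begin{equation}\label{fibre}
\Ric(\mathsf g)=\frac{b^2}{\lambda^2}\sum(\mathsf G\mathsf J\mathsf G)_{ij}\,\mathsf e_i\mathsf e_j-\frac{b^2}{2\lambda}\tr(\mathsf G\mathsf J)\,g_K .
\end{equation}
Every tensor $\sum c_{ij}\mathsf e_i\mathsf e_j+c\,g_K$ with constant coefficients has constant trace and zero divergence for $\mathsf g$. Indeed, it is a linear combination of $\mathsf g$ and of symmetric products of the Killing forms of the torus action, whose inner products are constant.

\subsection*{A.2. The total space}
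Let $\mathsf S=\frac12\mathsf g^{-1}d_{Y'}\mathsf g$, a $1$-form on $Y'$ with values in the endomorphisms of $TF$. By A.1 and the Codazzi equation, $\Ric(g)$ has no mixed components. The other ones are
\begin{align*}
\Ric(g)|_{TY'}&=\Ric(g')-\nabla\tr\mathsf S-\tr(\mathsf S\otimes\mathsf S),\\
\mathsf g^{-1}\Ric(g)|_{TF}&=\mathsf g^{-1}\Ric(\mathsf g)-\nabla^i\mathsf S_i-(\tr\mathsf S^i)\,\mathsf S_i .
\end{align*}
Write $h=h'+h''$ in the same way, and let hats refer to $g_{b,k}$. By A.1 again, the gauge form $\varpi=\beta_{g_{b,k}}(h)$ is a $1$-form on $Y'$, and
\begin{align*}
\varpi&=\hat\delta'h'-h'\big((\tr\hat{\mathsf S})^\sharp,\cdot\big)+\tr(\hat{\mathsf S}\,\hat{\mathsf g}^{-1}h'')+\tfrac12d\,\widehat{\tr}\,h,\\
\delta_g^*\varpi&=\delta_{g'}^*\varpi+\mathsf g\,\mathsf S(\varpi^\sharp).
\end{align*}
All these tensors have the block form of a transplanted tensor.

\subsection*{A.3. The rotating coframe}
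We have $\partial_x\mathsf e_i=b\sum_j\mathsf C_{ij}\mathsf e_j$, where
$$\mathsf C=\begin{pmatrix}0&-\frac12\\2&0\end{pmatrix}.$$
In this coframe, $\mathsf S$ is the direct sum of
$$\mathsf S'=\tfrac12\mathsf G^{-1}\big(d\mathsf G+b(\mathsf C^T\mathsf G+\mathsf G\mathsf C)\,dx\big)$$
and of $\frac12d\log\lambda$ times the identity of $TK$. When $\mathsf S'$ is differentiated, a term $b\,dx\otimes[\mathsf S',\mathsf C]$ has to be added.

So the components of $\mathcal E$ are polynomial in $b$, and they do not contain $x$ explicitly. At $b=0$ they are the formulas for the flat fibre $T^6$, that is, those of $X_0$. They are invariant under $x\mapsto-x$ combined with conjugation by $\operatorname{diag}(1,-1)$, since this conjugation fixes $\mathsf J$ and changes the sign of $\mathsf C$. Their invariance under $O(2)\times O(p+1)$ is clear. This proves (i).

In orthonormal components, each factor $b$ comes with a factor $f^{-1}=O(\rho)$, either through $|dx|=k/f$ or through \eqref{fibre}. Finally, the warped product formula gives
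$$\mathcal E(b,k,0)=\Ric\big(k^{-2}dx^2+\mathsf e_1^2+\mathsf e_2^2+g_K\big).$$
The orthonormal components of this tensor for $g_{b,k}$ are diagonal, and they are constants of size $O(b^2)$ times $f^{-2}$. Statements (ii) and (iii) now follow as in case I.

\begin{thebibliography}{CDLS}
\bibitem[An1]{An1} M.~T. Anderson, \emph{Topics in conformally compact Einstein metrics}, in: Perspectives in Riemannian geometry, CRM Proc. Lecture Notes 40, AMS, 2006; arXiv:math/0503243.
\bibitem[An2]{An2} M.~T. Anderson, \emph{Geometric aspects of the AdS/CFT correspondence}, in: AdS/CFT correspondence: Einstein metrics and their conformal boundaries, EMS, 2005; arXiv:hep-th/0403087.
\bibitem[Be]{Be} A.~L. Besse, \emph{Einstein manifolds}, Springer, 1987.
\bibitem[Bi]{Bi} O. Biquard, \emph{M\'etriques d'Einstein asymptotiquement sym\'etriques}, Ast\'erisque 265 (2000).
\bibitem[Bo]{Bo} C. B\"ohm, \emph{Non-compact cohomogeneity one Einstein manifolds}, Bull. Soc. Math. France 127 (1999), 135--177.
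\bibitem[BDR]{BDR} Y. Brihaye, T. Delsate, E. Radu, \emph{On the stability of AdS black strings}, arXiv:0710.4034.
\bibitem[CDLS]{CDLS} P.~T. Chru\'sciel, E. Delay, J.~M. Lee, D.~N. Skinner, \emph{Boundary regularity of conformally compact Einstein metrics}, J. Differential Geom. 69 (2005), 111--136.
\bibitem[CH]{CH} K. Copsey, G.~T. Horowitz, \emph{Gravity dual of gauge theory on $S^2\times S^1\times\R$}, JHEP 06 (2006), 021.
\bibitem[De]{De} E. Delay, \emph{Symmetry breaking Poincar\'e--Einstein metrics and non-extendable boundary Killing fields}, arXiv:2611.30754.
\bibitem[Ds]{Ds} T. Delsate, \emph{New stable phase of non uniform black strings in $AdS_d$}, arXiv:0808.2752.
\bibitem[DK]{DK} D. DeTurck, J. Kazdan, \emph{Some regularity theorems in Riemannian geometry}, Ann. Sci. \'Ecole Norm. Sup. 14 (1981), 249--260.
\bibitem[DH]{DH} A. Donos, S.~A. Hartnoll, \emph{Interaction-driven localization in holography}, Nature Phys. 9 (2013), 649--655.
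\bibitem[GP]{GP} E. Goldstein, S. Prokushkin, \emph{Geometric model for complex non-K\"ahler manifolds with $SU(3)$ structure}, Comm. Math. Phys. 251 (2004), 65--78.
\bibitem[GL]{GL} C.~R. Graham, J.~M. Lee, \emph{Einstein metrics with prescribed conformal infinity on the ball}, Adv. Math. 87 (1991), 186--225.
\bibitem[GrL]{GrL} R. Gregory, R. Laflamme, \emph{Black strings and $p$-branes are unstable}, Phys. Rev. Lett. 70 (1993), 2837--2840.
\bibitem[GPY]{GPY} D.~J. Gross, M.~J. Perry, L.~G. Yaffe, \emph{Instability of flat space at finite temperature}, Phys. Rev. D 25 (1982), 330--355.
\bibitem[Gu]{Gu} S.~S. Gubser, \emph{On non-uniform black branes}, Classical Quantum Gravity 19 (2002), 4825--4844.
\bibitem[HP]{HP} S.~W. Hawking, D.~N. Page, \emph{Thermodynamics of black holes in anti-de Sitter space}, Comm. Math. Phys. 87 (1983), 577--588.
\bibitem[Ka]{Ka} T. Kato, \emph{Perturbation theory for linear operators}, Springer, 1976.
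\bibitem[KN]{KN} S. Kobayashi, K. Nomizu, \emph{Foundations of differential geometry I}, Interscience, 1963.
\bibitem[Lee]{Lee} J.~M. Lee, \emph{Fredholm operators and Einstein metrics on conformally compact manifolds}, Mem. Amer. Math. Soc. 183 (2006), no.~864.
\bibitem[MRS]{MRS} R.~B. Mann, E. Radu, C. Stelea, \emph{Black string solutions with negative cosmological constant}, JHEP 09 (2006), 073.
\bibitem[Re]{Re} H.~S. Reall, \emph{Classical and thermodynamic stability of black branes}, Phys. Rev. D 64 (2001), 044005.
\bibitem[Ya]{Ya} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation I}, Comm. Pure Appl. Math. 31 (1978), 339--411.
\end{thebibliography}
\end{document}
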